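\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Convex Optimization with Noisy Oracles in Nearly Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimization of a convex function over a convex body in $\R^n$, given a membership oracle for the body, a noisy evaluation oracle for the function, and too little memory to hold an $n\times n$ matrix. We give an algorithm that uses $\widetilde O(n)$ bits. When the noise is proportional to the suboptimality of the query, it makes $\exp(O(\sqrt{\log n\cdot\log(1/\eps)}))$ queries, and we prove that every algorithm with $n^{2-\delta}$ bits needs this many, up to the constant in the exponent. When the noise is additive, it attains the optimal rate $\eps^{-2}$ up to a factor polynomial in $n$ and $\log(1/\eps)$. As a consequence, streaming linear regression with condition number $n^k$ can be solved in nearly linear memory from $n^{O(\sqrt k)}$ samples.
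\end{abstract}

\section{Introduction}

Lee, Sidford and Vempala \cite{LSV} showed that $\widetilde O(n^2)$ membership and evaluation queries suffice to minimize a convex function over a convex body. Recent lower bounds \cite{Kerger,ZZQL,Vempala} show that this count is essentially optimal. Their method, like the ellipsoid method \cite{GLS}, stores $\Omega(n^2)$ numbers, while gradient descent stores $O(n)$ numbers and needs $\mathrm{poly}(1/\eps)$ steps. Woodworth and Srebro \cite{WS} asked what is possible between these extremes.

We answer this question for noisy function values. We are given a membership oracle for a convex body $K$ with $B(x_0,r)\subseteq K\subseteq B(x_0,R)$, and unbiased noisy values of a convex function $f:K\to[0,1]$ with minimum $f^*$. We want $y\in K$ with $f(y)\le f^*+\eps$. Write $L=\log(nR/\eps r)$. We consider two kinds of noise. \emph{Additive} noise has bounded variance. \emph{Relative} noise has standard deviation at most $f(y)-f^*$ at the point $y$; it arises from sampling one term of a consistent least squares problem, for example. With quadratic memory, relative noise still allows $\mathrm{poly}(n,L)$ queries (Section~\ref{sec:cons}).

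For exact first-order oracles, Marsden, Sharan, Sidford and Valiant \cite{MSSV} proved that limited memory increases the query complexity of minimization. Their bound was strengthened in \cite{BZJa,CP,MNS}, but these lower bounds are all at most quadratic in $n$. Much larger lower bounds are known for the feasibility problem with a separation oracle \cite{Blanchard,YB}, and they do not transfer to minimization. The recursive cutting plane method of \cite{BZJb} saves a factor $p$ in memory at a cost exponential in $p$. Under additive noise, the methods that attain the optimal rate $\eps^{-2}$ \cite{AFHKR,LG,FHLM} maintain an ellipsoid or a covariance matrix. The linear-memory method of \cite{FKM} has rate $\eps^{-4}$.

Our main result determines the query complexity under relative noise, up to a constant in the exponent, for all memory sizes from nearly linear to polynomially subquadratic. The formal statements are Theorem~\ref{thm:upper} and Theorem~\ref{thm:lower}.

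\begin{thm}\label{thm:main}
Under relative noise, there is a randomized algorithm that finds an $\eps$-optimal point with $O(nL^3)$ bits of memory and $\exp(O(\sqrt{L\log(nL)}))$ queries.

Conversely, fix $\delta\in(0,1)$, let $K$ be the unit ball, and let $\exp(-n^{\delta/8})\le\eps\le n^{-C}$ for a sufficiently large constant $C$. For large $n$, every randomized algorithm with $n^{2-\delta}$ bits of memory needs $\exp(\Omega(\delta\sqrt{L\log(nL)}))$ queries, even for functions of the form $f(y)=\norm{Ay-b}$ with $f^*=0$.
\end{thm}

Thus at accuracy $\eps=n^{-k}$ the complexity is $n^{\Theta(\sqrt k)}$. Subquadratic memory rules out any fixed polynomial bound, yet nearly linear memory is enough to beat every power of $1/\eps$. The same algorithm handles additive noise.

\begin{thm}\label{thm:additive}
Suppose that the noise has variance at most $1$ and $R/r\le(n/\eps)^{O(1)}$. Then an $\eps$-optimal point can be found with $O(nL^3)$ bits of memory and $(nL)^{O(1)}/\eps^2$ queries.
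\end{thm}

The rate $\eps^{-2}$ is necessary with any amount of memory \cite{Shamir}. We know of no earlier method that attains it with $o(n^2)$ bits.

The algorithm never writes down its preconditioner. It recomputes the preconditioner from the oracle on demand, using a coarser preconditioner that is recomputed in the same way. Recursion over scales also appears in \cite{BZJb,KMSSVY}. What is new here is that one level can gain an arbitrary factor $1/t$ while calling the level below only $\mathrm{poly}(n,L)$ times, independently of $t$. To achieve this we store a single point, near which the gradients reveal all the missing directions (Section~\ref{sec:round}). We find that point by minimizing a randomly tilted function. The analysis applies to the Fenchel conjugate the principle, used in \cite{BE} and \cite[Lemma 9]{LSV}, that a convex function has little curvature at a random point. Section~\ref{sec:opt} turns this rounding procedure into an optimization algorithm.

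The lower bound (Section~\ref{sec:lower}) builds on the hidden kernel of \cite{MSSV}, the nested time periods of \cite{Blanchard}, and the idea from \cite{MNS} that a bounded memory confines near-kernel queries to a small subspace. Our instance is one fixed convex function. The noise is what allows each of its levels to be simulated from a low-dimensional restriction.

Section~\ref{sec:cons} gives consequences for membership oracles and for a conjecture of Sharan, Sidford and Valiant \cite{SSV} on linear regression. Our results have two limitations. The constants in our exponents are large. Also, the lower bound needs noise, so it does not decide whether exact oracles allow polynomially many queries in nearly linear memory \cite[Question 2]{WS}.

\section{Preliminaries}

We write $|u|$ for the Euclidean norm. For positive definite $P$ we let $\norm u_P=\sqrt{u^TPu}$ and $B_P(\rho)=\{u:\norm u_P\le\rho\}$. The dual norm is $\norm\cdot_{P^{-1}}$. Throughout, $d=n+1$.

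\subsection{Oracles and Memory}

Let $K$ be a convex body and let $f:K\to[0,1]$ be convex and continuous.

\begin{defn}[Membership Oracle]
Given $y\in\R^n$, the oracle reports whether $y\in K$.
\end{defn}

\begin{defn}[$\sigma$-Noisy Evaluation Oracle]
Given $y\in K$, the oracle returns a random number. Conditionally on the past, this number has mean $f(y)$ and variance at most $\sigma^2+(f(y)-f^*)^2$. Here $0\le\sigma\le1$, and $\sigma=0$ is relative noise.
\end{defn}

\begin{defn}[Memory]
An algorithm uses $M$ bits if its state between consecutive queries is a string of $M$ bits.
\end{defn}

The lower bound allows the algorithm unlimited computation between queries, a free clock and a free read-only random string. Our algorithm needs none of these.

\subsection{Stored Matrices}

The following conventions are in force until the end of Section~\ref{sec:opt}. We normalize $x_0=0$ and $R=1$, take $r$ to be a power of two, and assume that $L$ exceeds a large constant. The parameter $t$ is a power of two with
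\begin{equation}\label{eq:t}
t\le(nL)^{-C_0}\qquad\text{and}\qquad\log(1/t)=O(L).
\end{equation}
Exponents written as $O(1)$ do not depend on the constant $C_0$, which is chosen last.

All matrices below have eigenvalues $e^{\pm O(L)}$. So $O(L)$ bits per coordinate represent our vectors to within any required power of $t$, in every norm we use. We mention this rounding only where exact repeatability matters.

\begin{defn}[Stored Matrix]
A stored matrix is a positive definite matrix $P=\sum_{i=1}^ma_ia_i^T$, together with a procedure that returns the \emph{row} $a_i$ from data held in memory. We require that $m=O(dL)$, that the coordinates of $a_i$ are dyadic numbers with $O(L)$ bits, and that the procedure returns the same vector every time. We let $\cost(P)\ge1$ bound the number of queries it makes.
\end{defn}

Linear algebra in linear space is studied in \cite{LNY}. A slow version is enough for us.

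\begin{lem}\label{lem:linalg}
For a stored matrix $P$ and a vector $b$, we can compute $\det P$ exactly, and $Pb$ and $P^{-1}b$ to $O(L)$ bits, with $(dL)^{O(1)}$ row evaluations and $O(dL)$ additional bits. Within the same bounds we can sample from $\Nor(0,P)$ and $\Nor(0,P^{-1})$.
\end{lem}
\begin{proof}
Any entry of $P$ can be computed by one pass over the rows. By Cramer's rule, it suffices to compute determinants of integer matrices $A$ whose entries have $O(L)$ bits and are available on demand. Such a determinant has $O(dL)$ bits. We assemble it by Chinese remaindering, one prime larger than $d$ at a time. Modulo one prime, the traces of $A,\dots,A^d$ can be found by repeated matrix-vector products while holding $O(d)$ residues. Newton's identities then give $\det A$.

For independent standard Gaussians $\zeta_i$, the vectors $\sum_i\zeta_ia_i$ and $P^{-1}\sum_i\zeta_ia_i$ have the two stated distributions.
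\end{proof}

The next lemma is the random search method of \cite{NS}, run in the norm $\norm\cdot_P$.

\begin{lem}\label{lem:sgd}
Let $P$ be a stored matrix, $\Lambda=t^{-O(1)}$, and $c$ a constant. Let $H:\R^d\to\R$ be convex and $\Lambda$-Lipschitz for $\norm\cdot_P$, with a minimizer $u^*\in B_P(\Lambda)$. With probability $1-t^2$ we can find $u$ with $H(u)\le H(u^*)+t^c$. This takes $O(dL)$ additional bits, $t^{-O(1)}$ row evaluations, and $t^{-O(1)}$ evaluations of $H$ on $B_P(t^{-O(1)})$ to accuracy $t^{O(1)}$.
\end{lem}
\begin{proof}
Start at $0$ and repeat $u\leftarrow u-\eta\,\mu^{-1}(H(u+\mu z)-H(u))z$ with fresh $z\sim\Nor(0,P^{-1})$. For the analysis, use coordinates in which $P=I$. The step direction is an unbiased estimate of the gradient of $\E H(u+\mu z)$, and its second moment is at most $\Lambda^2(d+2)^2$. The smoothed function is within $\mu\Lambda\sqrt d$ of $H$. Expanding $|u-u^*|^2$ in the usual way shows that the average $\bar u$ of $T$ iterates satisfies
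\[
\E H(\bar u)-H(u^*)\le\frac{\Lambda^2}{2\eta T}+\frac{\eta\Lambda^2(d+2)^2}2+2\mu\Lambda\sqrt d.
\]
Suitable powers of $t$ for $\eta,\mu,T$ make this at most $t^{c+3}$. The iterates have norm $t^{-O(1)}$, so evaluation errors of a high enough power of $t$ add at most $t^{c+3}$. Now apply Markov's inequality.
\end{proof}

\subsection{Bodies and Gauges}

We work with two kinds of bodies in $\R^d$:
\[
D_i=(K\cap B(0,rt^{-i}))\times[1,3],\qquad C(a)=\{(y,s):y\in K,\ f(y)\le s\le a\}.
\]
We call the last coordinate the \emph{height}. The \emph{gap} of $C(a)$ is $\Delta=a-f^*$, and the algorithm will always know it within a factor of $4$. For $D_i$ we set $\Delta=\infty$.

For such a body $C$ and an interior point $x$, let
\[
\gamma(u)=\inf\{\lambda>0:x+u/\lambda\in C\},\qquad N(u)=\max(\gamma(u),\gamma(-u)).
\]
Then $N$ is a norm, with unit ball $(C-x)\cap(x-C)$. We call $(C,x,P)$ \emph{$c$-rounded} if
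\[
B_P(1)\subseteq C-x\subseteq B_P(t^{-c}).
\]
In this case $N\le\norm\cdot_P\le t^{-c}N$.

\begin{lem}\label{lem:gauge}
Let $(C,x,P)$ be $O(1)$-rounded and let $c$ be a constant. For $u\in B_P(t^{-c})$ we can evaluate $\gamma(u)$ to accuracy $t^c$ with
\[
E=t^{-O(1)}(1+\sigma^2/\Delta^2)
\]
queries and no row evaluations. The failure probability is $e^{-c'L}$ for any desired constant $c'$.
\end{lem}
\begin{proof}
We use binary search along the ray. For $D_i$, membership is exact. For $C(a)$, we test $y\in K$ and $s\le a$ exactly, and then compare $s$ with an average of noisy values of $f(y)$.

Since $s\le a$, we have $f(y)-f^*\le\Delta+|f(y)-s|$. By Chebyshev's inequality, $O(1+(\sigma^2+\Delta^2)/\delta^2)$ samples give the right answer with probability $0.9$ whenever $|f(y)-s|\ge\delta$. We take the majority of $O(L)$ such tests.

The body $C(a)$ contains a vertical segment of length $\Delta$, so $\Delta\norm{e_d}_P\le t^{-O(1)}$. Hence $x$ lies at least $\mu=t^{O(1)}\Delta$ above the graph of $f$. By convexity of $f(y)-s$, the test accepts the points of $x+(1-\delta/\mu)(C-x)$ and rejects those outside $x+(1+\delta/\mu)(C-x)$. Take $\delta=t^{2c+1}\mu$.
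\end{proof}

Our algorithm makes $e^{O(L)}$ gauge evaluations in total, so we assume from now on that they all succeed.

\begin{lem}\label{lem:linear}
Let $(C,x,P)$ be $O(1)$-rounded, let $\norm\theta_{P^{-1}}\le1$, and let $c$ be a constant. With probability $1-t^2$ we can minimize $\ip\theta\cdot$ over $C$ to accuracy $t^c$, using $t^{-O(1)}(\cost(P)+E)$ queries.
\end{lem}
\begin{proof}
Let $C-x\subseteq B_P(\Lambda)$ and put $H(u)=\ip\theta u+\Lambda\max(\gamma(u)-1,0)$. The point $u'=u/\max(1,\gamma(u))$ lies in $C-x$. Since $\ip\theta{u'}\ge-\Lambda$, it satisfies $\ip\theta{u'}\le H(u)$. Also $H(u)=\ip\theta u$ on $C-x$. So it suffices to apply Lemma~\ref{lem:sgd} to $H$ and rescale the result, shrinking it slightly more to absorb the error in $\gamma$.
\end{proof}

\section{From Membership to Rounding}\label{sec:round}

In this section $(C,x,P)$ is $O(1)$-rounded, $N$ is its norm, and $P=\sum_{i=1}^ma_ia_i^T$. Algorithm~1 produces a stored matrix that approximates $N$ better than $P$ does. Section~\ref{sec:point} analyzes the point chosen in its first step, and Section~\ref{sec:rows} analyzes the rows that it adds.

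\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1:} $\mathtt{Refine}(C,x,P)$
\begin{enumerate}
\item Draw $y\sim\Nor(0,t^8P)$. Let $w$ minimize
\[
\E_{z\sim\Nor(0,P^{-1})}N(w+z)+\tfrac12t^8\norm w_P^2-\ip yw.
\]
Compute and store a point $\hat w$ with $\norm{\hat w-w}_P\le t^{17}$.
\item Store a seed for pairwise independent pairs $(z_q,\omega_q)$, $q=1,\dots,t^{-36}$. Here $z_q\sim\Nor(0,P^{-1})$, and $\omega_q$ is uniform on $[0,1)^m$ and independent of $z_q$.
\item Set $Q=t^2P$, $h=t^{60}$ and $b_i=P^{-1}a_i$. For each $q$ in turn, let
\[
v_{qi}=\frac{N(\hat w+z_q+hb_i)-N(\hat w+z_q)}h,\qquad g_q=\sum_{i=1}^mt^{13}\left\lfloor t^{-13}v_{qi}+\omega_{qi}\right\rfloor a_i.
\]
If $\det(Q+t^{-18}g_qg_q^T)>2\det Q$, add the row $t^{-9}g_q$ to $Q$ and store the index $q$.
\end{enumerate}
\textbf{Output:} $Q$.
\end{minipage}}\end{center}

The steps of the algorithm are affine invariant. In the analysis we therefore use coordinates in which $P=I$, so that $N\le|\cdot|$. We let $z$ denote a standard Gaussian vector.

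\subsection{A Point That Reveals Every Direction}\label{sec:point}

Let $\psi(u)=\E N(u+z)$. This function is smooth, convex and $1$-Lipschitz, and $\psi\ge N$ by Jensen's inequality. Gaussian integration by parts gives, for every unit vector $u$,
\begin{equation}\label{eq:stein}
u^T\nabla^2\psi(w)u=\E\ip{\nabla N(w+z)}u\ip zu\le\left(\E\ip{\nabla N(w+z)}u^2\right)^{1/2}\le1.
\end{equation}

\begin{lem}\label{lem:tilt}
With probability at least $1-t$ over $y$, every unit vector $u$ with $N(u)\ge t$ satisfies
\[
\E_z\ip{\nabla N(w+z)}u^2\ge t^{16}.
\]
\end{lem}
\begin{proof}
Put $\rho=t^4$, write $y=\rho\zeta$ with $\zeta$ standard Gaussian, and let $F=\psi+\rho^2|\cdot|^2/2$. The minimizer $w=w(\zeta)$ solves $\nabla F(w)=\rho\zeta$. So it is a smooth Lipschitz function of $\zeta$, with Jacobian $\rho B$, where $B=(\nabla^2F(w))^{-1}$. Comparing $w$ with $0$ gives
\[
N(w)\le\psi(w)\le\psi(0)+\rho\ip\zeta w-\tfrac12\rho^2|w|^2\le\sqrt d+\tfrac12|\zeta|^2.
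\]
Hence $\E N(w)^2\le4d^2$.

By Auerbach's lemma there are vectors $\phi_1,\dots,\phi_d$ such that $|\ip{\phi_j}u|\le N(u)\le\sum_i|\ip{\phi_i}u|$ for all $u$ and $j$. In particular $|\phi_j|\le1$. Integrating by parts in $\zeta$,
\[
\rho\,\E\,\phi_j^TB\phi_j=\E\ip{\phi_j}w\ip{\phi_j}\zeta\le2d.
\]
By Markov's inequality, $\sum_j\phi_j^TB\phi_j\le2d^2/(\rho t)$ with probability at least $1-t$. On this event, Cauchy--Schwarz gives for every $u$
\[
N(u)^2\le d\sum_j\ip{\phi_j}u^2\le d\Big(\sum_j\phi_j^TB\phi_j\Big)u^TB^{-1}u\le\frac{2d^3}{t^5}\,u^T\nabla^2F(w)u.
\]
If $|u|=1$ and $N(u)\ge t$, then $u^T\nabla^2F(w)u\ge t^7/(2d^3)\ge2t^8$. The quadratic term of $F$ contributes only $t^8$, so $u^T\nabla^2\psi(w)u\ge t^8$. The claim follows from \eqref{eq:stein}.
\end{proof}

We compute $\hat w$ with Lemma~\ref{lem:sgd}, as follows. Except with probability $t$ we have $|y|\le1$, and then $|w|\le2t^{-8}$. Continue the quadratic term linearly in $|w|$ outside the ball of radius $4t^{-8}$. This makes the objective $6$-Lipschitz without changing its minimizer. By strong convexity on that ball, accuracy $t^{43}$ in value gives distance at most $t^{17}$. Finally, $\psi$ can be evaluated to accuracy $t^{O(1)}$ by averaging $t^{-O(1)}$ samples, by Gaussian concentration.

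\subsection{Rows That Can Be Recomputed}\label{sec:rows}

The seed consists of two uniform vectors $U,U'\in\mathbb F_\pi^{2m}$, for a sufficiently large prime $\pi$ with $O(L)$ bits. The vectors $U+qU'$ are pairwise independent and uniform. Dividing by $\pi$, we treat their coordinates as numbers in $[0,1)$. The last $m$ of them form $\omega_q$. The Gaussian quantile function maps the first $m$ to numbers $\zeta_i$, and $z_q=P^{-1}\sum_i\zeta_ia_i$.

In the analysis we perturb the first $m$ coordinates independently within their intervals of length $1/\pi$. This makes each $z_q$ exactly Gaussian and keeps the pairs pairwise independent. Outside an event of negligible probability, the change is of the size of a rounding error.

\begin{lem}\label{lem:rows}
With probability $1-t$ the following hold for every $q$.
\begin{enumerate}
\item $|g_q-\nabla N(\hat w+z_q)|\le t^{11}$.
\item Any estimates of the numbers $v_{qi}$ to accuracy $t^{60}$ yield exactly the vector $g_q$.
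\end{enumerate}
\end{lem}
\begin{proof}
We have $|b_i|\le1$, and $\sum_i\ip g{b_i}a_i=g$ for every $g$. By convexity, $v_{qi}-\ip{\nabla N(\hat w+z_q)}{b_i}$ is nonnegative. By \eqref{eq:stein}, its expectation is
\[
\frac{\psi(\hat w+hb_i)-\psi(\hat w)}h-\ip{\nabla\psi(\hat w)}{b_i}\le\frac h2.
\]
So with probability at least $1-mt^{-36}t^{48}$, all of these differences are at most $t^{12}$. After the rounding in step 3, each coefficient of $g_q$ has error at most $3t^{12}$. Since $\sum_ia_ia_i^T=I$, the error in $g_q$ is at most $3\sqrt m\,t^{12}\le t^{11}$.

For the second claim, define $v_{qi}$ at the rounded points that the algorithm actually computes. These are deterministic functions of the stored data and do not depend on $\omega_q$. So $t^{-13}v_{qi}+\omega_{qi}$ is within $t^{47}$ of an integer with probability $O(t^{47})$. Take a union bound over $q$ and $i$.
\end{proof}

Rounding with a random shift to make a randomized computation repeatable goes back to \cite{SZ}.

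\begin{thm}\label{thm:refine}
With probability $1-O(t)$, $\mathtt{Refine}$ outputs a matrix $Q$ such that
\[
N(u)\le\norm u_Q\le2t\norm u_P+t^{-10}N(u)\quad\text{for all }u.
\]
It adds $O(d\log(1/t))$ rows and $O(dL^2)$ stored bits, and makes $t^{-O(1)}(\cost(P)+E)$ queries. Moreover,
\begin{equation}\label{eq:cost}
\cost(Q)\le(dL)^{O(1)}(\cost(P)+E).
\end{equation}
\end{thm}
\begin{proof}
Suppose that $m'\le t^{-36}$ rows are added. Each one doubles the determinant, and $|g_q|\le2$. Thus $2^{m'}\le(1+4m't^{-20})^d$, so $m'=O(d\log(1/t))\le1/t$. By Lemma~\ref{lem:rows}, $|\ip{g_q}u|\le N(u)+t^{11}|u|$. Therefore
\[
\norm u_Q\le t|u|+t^{-9}\sqrt{m'}\,(N(u)+t^{11}|u|)\le2t|u|+t^{-10}N(u).
\]

For the lower bound, let $|u|=1$. If $N(u)\le t$, use $Q\succeq t^2I$. Now suppose that $N(u)\ge t$. The laws of $w+z$ and $\hat w+z$ are within $t^{17}$ in total variation. By pairwise independence and Chebyshev's inequality, with probability $1-t^2$ the average of $\nabla N\nabla N^T$ over the points $\hat w+z_q$ is within $t^{17}$ of its expectation in Frobenius norm. This event does not depend on $u$. By Lemma~\ref{lem:tilt}, some $q$ therefore satisfies $\ip{\nabla N(\hat w+z_q)}u^2\ge t^{16}-2t^{17}$. By Lemma~\ref{lem:rows}, $|\ip{g_q}u|\ge t^9$.

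The final matrix satisfies $\norm{t^{-9}g_q}_{Q^{-1}}\le1$ for every $q$. This is clear if the row was added. If it was not, the inequality held when $q$ was examined, and $Q$ has only grown since. Hence $\norm u_Q\ge t^{-9}|\ip{g_q}u|\ge1\ge N(u)$.

We store the description of $C$, the points $x$ and $\hat w$, a seed of $O(mL)$ bits, and $m'$ indices. Recomputing a new row takes $m+1$ linear solves with $P$, $O(m)$ further row evaluations, and $O(m)$ evaluations of $N$. By Lemmas~\ref{lem:linalg} and~\ref{lem:gauge}, this proves \eqref{eq:cost}. Steps 1 and 3 consist of $t^{-O(1)}$ operations of these kinds.
\end{proof}

Note that in \eqref{eq:cost} the coefficient of $\cost(P)$ does not depend on $t$. The long search for $\hat w$ and for the indices is done once, and averaging the noise needs no row evaluations.

\section{From Rounding to Optimization}\label{sec:opt}

Rounding $N$ describes $C$ well only when $x$ is not too close to the boundary. Algorithm~2 finds such a point.

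\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 2:} $\mathtt{Center}(C,x,P)$
\begin{enumerate}
\item Let $N$ be the norm of $C$ at the current $x$. Multiply $P$ by a fixed power of $1/t$ so that $N\le\norm\cdot_P$. Apply $\mathtt{Refine}$ $O(1)$ times to get $Q$ with $N\le\norm\cdot_Q\le t^{-11}N$.
\item For $O(\log(1/t))$ uniformly random $\theta$ with $\norm\theta_{Q^{-1}}=1$, maximize $\ip\theta\cdot$ over $C$ to accuracy $1$ using Lemma~\ref{lem:linear}.
\item If one of the points $y$ found has $\norm{y-x}_Q\ge t^{-12}$, set $x\leftarrow x+(y-x)/(2d)$, discard $Q$, and return to step 1 with the original $P$.
\end{enumerate}
\textbf{Output:} $(x,Q)$.
\end{minipage}}\end{center}

\begin{lem}\label{lem:center}
Suppose that $(C,x,P)$ is $c$-rounded for a constant $c$. With probability $1-O(tdL^2)$, $\mathtt{Center}$ outputs $(x,Q)$ such that $(C,x,Q)$ is $13$-rounded. The matrix $Q$ comes from $P$ by a scaling and $O(1)$ calls to $\mathtt{Refine}$. The number of queries is $t^{-O(1)}(\cost(P)+E)$.
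\end{lem}
\begin{proof}
Let $S$ be the unit ball of $N$. Consider a move in step 3, and put $\alpha=1/(2d)$ and $v=\alpha(y-x)$. By convexity, the new unit ball $S'$ contains $(1-\alpha)S$ and $\pm v$. Let $V$ be the volume of the projection of $S$ onto $v^\perp$. Steiner symmetrization gives $\vol(S')\ge(2|v|/d)(1-\alpha)^{d-1}V$. The longest chord of $S$ parallel to $v$ is the central one, so $\vol(S)\le2|v|V/N(v)$. Since $N(y-x)\ge1/t$,
\[
\frac{\vol(S')}{\vol(S)}\ge\frac1{4d^2t}\ge4.
\]
Even after $x$ is rounded, the volume doubles and $S'\supseteq(1-1/d)S$.

Initially $S\supseteq B_P(1)$, and $S\subseteq B_P(2t^{-c})$ always. So there are at most $d\log_2(2t^{-c})$ moves, and $S\supseteq B_P(t^{2c}/4)$ throughout. Hence the scaling in step 1 always gives an $O(1)$-rounded triple.

If $\norm\cdot_P\le\kappa N$, one call to $\mathtt{Refine}$ replaces $\kappa$ by $2t\kappa+t^{-10}$. So $O(1)$ calls bring $\kappa=t^{-O(1)}$ down to $t^{-11}$.

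Finally, suppose that some $u\in C-x$ has $\norm u_Q>t^{-13}$. Each $\theta$ satisfies $\ip\theta u\ge\norm u_Q/(4\sqrt d)\ge2t^{-12}$ with probability at least $1/4$, and such a $\theta$ triggers a move. So, except with probability $t$ per round, the algorithm stops only when $C-x\subseteq B_Q(t^{-13})$.
\end{proof}

The exponent $13$ in the conclusion does not depend on $c$. This is why the loss does not accumulate from one body to the next.

\begin{thm}\label{thm:upper}
Let $t$ satisfy \eqref{eq:t}, where $C_0$ is a sufficiently large constant. Given a membership oracle for $K$ and a $\sigma$-noisy evaluation oracle for $f$, we can find $y\in K$ with $f(y)\le f^*+\eps$, with probability $0.9$, using $O(nL^3)$ bits of memory and
\[
t^{-O(1)}\left(\frac{\sigma^2}{\eps^2}+(nL)^{O(L/\log(1/t))}\right)
\]
queries.
\end{thm}
\begin{proof}
We apply $\mathtt{Center}$ to a sequence of bodies, each time starting from the previous output.

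\emph{The bodies.} Let $o=(0,2)$. The body $D_0$ is rounded at $o$ by the explicit matrix $\mathrm{diag}(r^{-2}I_n,1)$. We have $D_i\subseteq D_{i+1}\subseteq o+(D_i-o)/t$. So a pair $(x,P)$ that is $13$-rounded for $D_i$ is $15$-rounded for $D_{i+1}$. Once $rt^{-i}\ge1$ we have $D_i\subseteq C(3)\subseteq o+2(D_i-o)$, and we pass to $C(3)$ in the same way.

Now let $(C(a),x,P)$ be $13$-rounded, with gap $\Delta$. Heights in $C(a)$ range over an interval of length $\Delta$, so $\norm{e_d}_{P^{-1}}\le\Delta$. By Lemma~\ref{lem:linear} we can find $z=(y,s)\in C(a)$ with $s\le f^*+t\Delta$.

If $a-s\le\eps$ we output $y$. In this case $f(y)-f^*\le t\Delta\le t\eps/(1-t)\le\eps$.

Otherwise let $a'=s+t(a-s)$. The new gap lies in $[t\Delta,2t\Delta]$, and $t(a-s)$ estimates it within a factor of $4$. We have $z+t(C(a)-z)\subseteq C(a')\subseteq C(a)$. So $C(a')$ is $15$-rounded at $z+t(x-z)$ by $4t^{-2}P$, with room to spare for rounding errors.

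In all there are $J=O(1+L/\log(1/t))$ bodies, and every gap is at least $t\eps$.

\emph{Queries.} Let $P_j$ and $\Delta_j$ be the matrix and the gap of the $j$th body. By \eqref{eq:cost} and Lemma~\ref{lem:center}, there is an absolute constant $c$ such that
\[
\cost(P_j)\le(dL)^c\left(\cost(P_{j-1})+t^{-O(1)}(1+\sigma^2\Delta_j^{-2})\right).
\]
We have $\Delta_j^{-2}\le(2t)^{2(J-j)}\Delta_J^{-2}$. For $C_0$ large we also have $4t^2(dL)^c\le1/2$, so the terms containing $\sigma$ form a geometric series. Therefore
\[
\cost(P_j)\le t^{-O(1)}\left((dL)^{cJ}+\sigma^2/\eps^2\right)\quad\text{for all }j.
\]
The total number of queries is larger by a factor $t^{-O(1)}$.

\emph{Memory.} At any time the results of $O(J)$ calls to $\mathtt{Refine}$ are in use. They contribute $O(Jd\log(1/t))=O(dL)$ rows. Each call or scaling lengthens the coordinates of a row by $O(\log(1/t))$ bits, for a total of $O(L)$. So all our matrices are stored matrices, and their eigenvalues are $e^{\pm O(L)}$. The stored data take $O(JdL^2)=O(nL^3)$ bits. The recursion that evaluates a row has depth $O(J)$ and uses $O(dL)$ bits per level.

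The failure probability is $O(JtdL^2)$ plus that of the gauge evaluations, which is below $0.1$ for $C_0$ large.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

In this section $K$ is the unit ball and $L=\log(n/\eps)$. The oracle returns $f(y)(1+\theta U)$, where $0<\theta\le1/2$ and $U$ is a fresh uniform number in $[-1,1]$. When $f^*=0$ this is relative noise, and every answer is correct within a factor $1\pm\theta$.

\begin{thm}\label{thm:lower}
There is a constant $c>0$ with the following property. Let $M\ge n$, and suppose that $b=\lfloor cn^2/(ML^3)\rfloor\ge2$. Let $p\ge1$ be an integer with
\begin{equation}\label{eq:p}
p\left(p\log b+\log(d^4/\theta)\right)\le\log(1/\eps).
\end{equation}
Consider any randomized algorithm with $M$ bits of memory that finds an $\eps$-optimal point with probability $1/2$ for every $1$-Lipschitz convex $f:K\to[0,1]$ with $f^*=0$. It makes at least $b^p$ queries in the worst case.
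\end{thm}

\subsection{The Hard Function}

Let $m=\lfloor d/(4p)\rfloor$, and let $A_1,\dots,A_p$ be independent $m\times d$ standard Gaussian matrices. Set
\[
\rho=\theta d^{-4}b^{-p},\qquad w_k=\frac{\rho^{k-1}}{6\sqrt d}\quad(0\le k\le p),\qquad\Phi(x)=\max_{1\le k\le p}w_k|A_kx|,
\]
and let $f(y)=\Phi(y,1)$. Condition \eqref{eq:p} says that $\rho^p\ge\eps$.

Since $b\ge2$ and $c$ is small, $n$ is large and $p\le L\le n^{1/3}$. The common kernel of the $A_k$ is a uniformly random subspace of dimension at least $3d/4$. So with probability $0.99$ two things hold: $\norm{A_k}\le3\sqrt d$ for every $k$, and the projection of $e_d$ onto the kernel has squared length at least $2/3$. Call this event $\mathcal E$. On $\mathcal E$ we have $\Phi\le|\cdot|/2$, and the kernel contains a point $(y,1)$ with $|y|\le1$. Thus $f$ belongs to the class in the theorem.

We let the algorithm query any nonzero $x\in\R^d$. We count its output as one more query, and we fix its random string. For $0\le k\le p$ define
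\[
\Phi_k(x)=\max\Big(\eps|x|,\ \max_{1\le j\le k}w_j|A_jx|\Big).
\]
We analyze the run in which the oracle uses $\Phi_p$ in place of $\Phi$. We will show that $\Phi_p(x)>\eps|x|$ at every query, so this run coincides with the true one.

Call a sequence $x_1,x_2,\dots$ \emph{$k$-free} if, for every $i$,
\[
\Phi_k(x_i)\le\frac{w_k}{4d}\,\dist\left(x_i,\mathrm{span}(x_1,\dots,x_{i-1})\right).
\]
Informally, its members are much closer to the kernels of $A_1,\dots,A_k$ than to the span of their predecessors. Every subsequence of a $k$-free sequence is $k$-free. Put
\[
s_0=\lceil8M/m\rceil,\qquad s=\lceil s_0\log_2(2\sqrt d/\eps)\rceil,\qquad T_k=sb^k.
\]
Since $m\ge d/(8L)$ and $s=O(ML/m)$, our choice of $b$ gives $bs\le m/2$ when $c$ is small.

Divide the first $T_p$ queries into consecutive \emph{$k$-windows} of length $T_k$. Call a $k$-window \emph{bad} if its queries contain a $k$-free subsequence of length $s+1$. No $0$-window is bad, since it has only $s$ queries.

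\subsection{Simulating One Level}

To a $k$-window with $k\ge1$ we attach a subspace $F$. Initially $F=\{0\}$. A query $x$ is added to $F$ whenever $\Phi_{k-1}(x)\le\frac{w_{k-1}}{4d}\dist(x,F)$. This rule does not involve $A_k$. Once $x$ has been processed,
\begin{equation}\label{eq:near}
\dist(x,F)\le\frac{4d\,\Phi_{k-1}(x)}{w_{k-1}}=\frac{4d\rho\,\Phi_{k-1}(x)}{w_k}.
\end{equation}
The added queries form a $(k-1)$-free sequence. So if none of the $b$ subwindows of length $T_{k-1}$ is bad, then $\dim F\le bs$ at the end.

Say that the window is \emph{$j$-degenerate} if the final $F$ has dimension at most $bs$ and contains a $j$-dimensional subspace on which $|A_kv|\le|v|/\sqrt d$.

\begin{lem}\label{lem:gauss}
Let $G$ be an $m\times D$ standard Gaussian matrix with $D\le m/2$. The probability that $|Gv|\le|v|/\sqrt d$ on some $j$-dimensional subspace is at most $2^{-mj/4}$.
\end{lem}
\begin{proof}
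Take a basis of such a subspace, and choose a set $I$ of $j$ coordinates whose minor is largest in absolute value. After a change of basis, the basis vectors restrict to the identity on $I$ and have all entries in $[-1,1]$. They have length at most $\sqrt d$. So each column of $G$ indexed by $I$ is within distance $1$ of the span of the columns outside $I$.

For a fixed $I$, the squares of these distances are independent $\chi^2$ variables with $q\ge m/2$ degrees of freedom. Each is at most $1$ with probability at most $(e/q)^{q/2}\le2^{-m/2}$. A union bound over $I$ gives $(D2^{-m/2})^j\le2^{-mj/4}$.
\end{proof}

\begin{lem}\label{lem:simulate}
Let $\tau=24d^{3/2}\rho/\theta$. For a given $k$-window, the probability that $\mathcal E$ holds and the window is $s_0$-degenerate is at most $T_k\tau+2^{-M}$. For the single $p$-window, the probability that $\mathcal E$ holds and it is $1$-degenerate is at most $T_p\tau+2^{-m/4}$.
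\end{lem}
\begin{proof}
Consider a simulation of the window in which the oracle first updates $F$ and then uses $A_k\Pi_Fx$ in place of $A_kx$. Here $\Pi_F$ is the orthogonal projection onto $F$. Stop both the real and the simulated window if $\dim F$ is about to exceed $bs$.

On $\mathcal E$, inequality \eqref{eq:near} shows that the substitution changes $\Phi_p(x)$ by at most
\[
3\sqrt d\,w_k\dist(x,F)\le12d^{3/2}\rho\,\Phi_p(x).
\]
A relative change of $\eta$ in the value changes the law of the answer by at most $2\eta/\theta$ in total variation. The noise is fresh. Hence, conditionally on all the matrices and on the memory state at the start of the window, the real and simulated transcripts are within $T_k\tau$ in total variation.

Now fix a start state, the noise in the window, and all the matrices except $A_k$, and run the simulation. It builds an orthonormal basis $u_1,u_2,\dots$ of $F$ in which each $u_i$ is determined by $A_ku_1,\dots,A_ku_{i-1}$. Extend this basis by a fixed rule to exactly $bs$ vectors. The vectors $A_ku_i$ are then independent standard Gaussians. By Lemma~\ref{lem:gauss}, the simulation is $j$-degenerate with probability at most $2^{-mj/4}$.

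The true start state may depend on $A_k$, but it takes only $2^M$ values. For $j=s_0$, a union bound over them gives $2^M2^{-ms_0/4}\le2^{-M}$. The $p$-window starts from the fixed initial state, so no union bound is needed there.
\end{proof}

\subsection{Counting Free Queries}

\begin{lem}\label{lem:count}
Suppose that $\mathcal E$ holds, and that a $k$-window has $\dim F\le bs$ and is not $j$-degenerate. Then there is a subspace $Z$ with $\dim Z<j$ such that every query $x$ of the window satisfies
\begin{equation}\label{eq:Z}
\dist(x,Z)\le2\sqrt d\,\Phi_k(x)/w_k.
\end{equation}
If $j=s_0$, the window is not bad.
\end{lem}
\begin{proof}
Let $Z$ be spanned by the right singular vectors of $A_k|_F$ with singular value at most $1/\sqrt d$. Then $\dim Z<j$, and $\dist(v,Z)\le\sqrt d\,|A_kv|$ for all $v\in F$. With $e=x-\Pi_Fx$, we get
\[
\dist(x,Z)\le|e|+\sqrt d\left(|A_kx|+3\sqrt d\,|e|\right)\le\left(\sqrt d+16d^2\rho\right)\Phi_k(x)/w_k,
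\]
where the last step uses \eqref{eq:near}. Since $\rho\le d^{-4}$, this proves \eqref{eq:Z}.

Now let $j=s_0$ and suppose that $x_1,\dots,x_{s+1}$ is $k$-free. Divide each $x_i$ by its distance to the span of its predecessors, and let $Y$ be the matrix with these columns. The product of the singular values of $Y$ is $1$. Since $\Phi_k(x)\ge\eps|x|$, the columns have length at most $1/\eps$, so $\norm Y\le\sqrt d/\eps$. By \eqref{eq:Z}, each column is within $1/(2\sqrt d)$ of $Z$. Thus $Y$ is within $1/2$ in operator norm of a matrix of rank at most $s_0$, and all but $s_0$ of its singular values are at most $1/2$. Therefore
\[
1\le(\sqrt d/\eps)^{s_0}\,2^{-(s+1-s_0)},
\]
which contradicts the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We sum the bounds of Lemma~\ref{lem:simulate} over all windows at all levels. The total is at most
\[
pT_p\tau+pT_p2^{-M}+2^{-m/4}.
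\]
The first term equals $24psd^{-5/2}\le24/\sqrt d$. The second is negligible, because $T_p\le d/\eps$ and $\log(1/\eps)\le n^{1/3}$. So with probability at least $0.9$, the event $\mathcal E$ holds, no $k$-window with $k<p$ is $s_0$-degenerate, and the $p$-window is not $1$-degenerate.

On this event, induction on $k$ using Lemma~\ref{lem:count} shows that no $k$-window with $k<p$ is bad. Hence the $p$-window has $\dim F\le bs$, and \eqref{eq:Z} holds for it with $Z=\{0\}$. So each of the first $T_p$ queries satisfies
\begin{equation}\label{eq:final}
\Phi_p(x)\ge\frac{w_p}{2\sqrt d}\,|x|=\frac{\rho^{p-1}}{12d}\,|x|\ge\frac{d^3}{12}\,\eps|x|.
\end{equation}
In particular $\Phi_p(x)=\Phi(x)$ at all of these queries, so the run is the true run.

An algorithm that makes fewer than $b^p$ queries has its output among these points. Since $|(y,1)|\ge1$, the output satisfies $f(y)>\eps$. The bound $0.9$ holds for every random string, so some instance in $\mathcal E$ has success probability below $1/2$.
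\end{proof}

\section{Consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, apply Theorem~\ref{thm:upper} with $\sigma=0$ and $\log(1/t)\approx C_0\sqrt{2L\log(nL)}$. This choice satisfies \eqref{eq:t}, because $\log(nL)\le2L$.

For the lower bound, apply Theorem~\ref{thm:lower} with $M=n^{2-\delta}$ and $\theta=1/2$. In the stated range we have $L=\Theta(\log(1/\eps))$, $\log(nL)=\Theta(\log n)$, and $n^{\delta/2}\le b\le n$ for large $n$. So \eqref{eq:p} holds for some $p=\Omega(\sqrt{L/\log n})$. The hard function is a norm of an affine function of $y$.
\end{proof}

The same choice of $p$ works for every $\theta\ge\exp(-\sqrt{L\log n})$. So the lower bound persists even when the relative noise is this small.

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Here $L=O(\log(n/\eps))$. Apply Theorem~\ref{thm:upper} with $\sigma=1$ and $t\approx(nL)^{-C}$. If the constant $C$ is large, the second term in the bound is $e^{O(L/C)}\le n/\eps$.
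\end{proof}

If we keep every row in memory, which takes $O(n^2L^2)$ bits, then $\cost(P)=1$ throughout. With $t\approx(nL)^{-C_0}$, the algorithm then makes $(nL)^{O(1)}$ queries under relative noise. So the superpolynomial bound in Theorem~\ref{thm:main} is caused by the memory constraint.

\subsection{Approximate Membership Oracles}

The algorithm of \cite{LSV} depends only polylogarithmically on $R/r$. With subquadratic memory this is impossible, if the oracle may err in a shell of relative width $\theta$ around the boundary.

\begin{cor}
Let $M,\eps,\theta,b,p$ be as in Theorem~\ref{thm:lower}. Consider symmetric convex bodies $K'$ with $B(0,1)\subseteq K'\subseteq B(0,1/\eps)\subset\R^d$, given by a randomized membership oracle that is correct outside $(1+2\theta)K'\setminus(1-2\theta)K'$. With $M$ bits of memory, it takes at least $b^p$ queries to find, with probability $1/2$, a point of $K'$ that maximizes a given linear function within a factor of $d^2$.
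\end{cor}
\begin{proof}
Let $K'=\{\Phi_p\le1\}$, and let the oracle accept $x$ when $\Phi_p(x)(1+\theta U)\le1$. On $\mathcal E$ we have $\max_{x\in K'}x_d\ge\sqrt{2/3}/\eps$. By \eqref{eq:final}, with probability $0.9$ an output in $K'$ has $x_d\le12/(d^3\eps)$.
\end{proof}

\subsection{Streaming Linear Regression}

We receive a stream of independent examples $(a,\ip a{x^*}+\eta)$. Here $|x^*|\le1$, and $a\sim\Nor(0,\Sigma)$ for an unknown $\Sigma$ with $\kappa^{-1}I\preceq\Sigma\preceq I$. The noise $\eta$ is independent of $a$, has mean zero, and satisfies $\eta^2\le\alpha^2/\kappa$, where $\alpha<1$ is the target error.

\begin{cor}\label{cor:regression}
Let $L=\log(n\kappa/\alpha)$. With $O(nL^3)$ bits of memory and one pass over $\exp(O(\sqrt{L\log(nL)}))$ examples, we can find $x$ with $|x-x^*|\le\alpha$ with probability $0.9$.
\end{cor}
\begin{proof}
Let $K$ be the unit ball, and let $f(x)=(\norm{x-x^*}_\Sigma^2+\E\eta^2)/5$. The squared residual of a fresh example at $x$ has mean $5f(x)$ and variance at most $4\norm{x-x^*}_\Sigma^4+3(\alpha^2/\kappa)^2$. Averaging four of them and dividing by $5$ gives a $\sigma$-noisy oracle for $f$, with $\sigma=\alpha^2/(5\kappa)$. Apply Theorem~\ref{thm:upper} with $\eps=\sigma$ and with $t$ as in the proof of Theorem~\ref{thm:main}. An $\eps$-optimal point is within $\alpha$ of $x^*$.
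\end{proof}

Sharan, Sidford and Valiant \cite{SSV} conjectured that, for $\kappa$ polynomial in $n$, recovering $x^*$ to constant error requires either $\Omega(n^2)$ bits or $n\cdot\mathrm{poly}(\kappa)$ examples. For $\kappa=n^k$ with $k\ge1$, Corollary~\ref{cor:regression} uses nearly linear memory and $\kappa^{O(1/\sqrt k)}$ examples. So the conjecture is false if the exponent of $\kappa$ is required to be a positive absolute constant. The corollary says nothing when $k$ is small. Theorem~\ref{thm:lower} does not apply to this model, because an example reveals more than a function value.

\end{document}
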